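\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Corollary}[Thm]{Corollary}
\newtheorem{Proposition}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}
\newtheorem{Example}[Thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\sHom}{R\mathcal{H}om}

\title{Higher medial sheets and concurrent normals of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The concurrent normals conjecture predicts that a convex body in $\R^n$ has an interior point lying on $2n$ normals. It has been proved for $n\le4$, while for $n\ge5$ the general lower bound has been six. For bodies with $C^2$ boundary of positive curvature, we show that some point of $\R^n$ lies on ten normals if $n\ge5$, and that some interior point lies on eight normals if $n\ge4$. The first bound is sharp in $\R^5$. It settles the five-dimensional problem when the position of the point is unrestricted. It also proves the conjecture in $\R^5$, as stated, for bodies whose third centers of curvature are interior points.

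Both bounds come from a structure theorem for a sequence of Maxwell sets, the first of which is the medial axis. We cut the family of sublevel sets of the support function into components according to homological degree. Each cut creates new singularities only along one of these Maxwell sets, and the global topology of a component forces them to cross.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K\subset\R^n$ be a convex body. We call $K$ \emph{smooth} if its boundary is $C^2$ and has positive Gauss curvature, and we assume this throughout. A point $v$ \emph{lies on $N$ normals} if it belongs to the normal lines at $N$ or more distinct points of $\partial K$. Our aim is to find points lying on many normals.

The model is an ellipsoid with distinct axes. Its center lies on $2n$ normals, and no point lies on more. The \emph{concurrent normals conjecture} asserts that every convex body in $\R^n$ has an interior point lying on $2n$ normals; see Croft, Falconer and Guy \cite[A3]{CFG}. Heil \cite{H1,H2} proved it for $n\le3$, and found an interior point on six normals for every $n\ge3$. Pardon \cite{P} proved it for $n=4$ when the boundary is $C^{1,1}$, by turning a counterexample into a retraction of $K$ onto $\partial K$. Martinez-Maure \cite{MM} and Grebennikov and Panina \cite{GP} showed, under mild conditions, that points on six normals occur along or near almost every normal. Polytopes behave differently, and for them larger bounds are known \cite{NPS,NP}; see Siersma \cite{S} for a recent account. To our knowledge, six has remained the best bound for general smooth bodies in every dimension $n\ge5$, even if the point is allowed to lie outside $K$.

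We prove the following in Section~\ref{S:normals}.
\begin{itemize}
\item If $n\ge5$, some point of $\R^n$ lies on \emph{ten} normals. An interior point does so if the centers of curvature belonging to the third smallest principal radius lie in $\inte K$.
\item If $n\ge4$, some interior point lies on \emph{eight} normals.
\end{itemize}
Thus in $\R^5$, the first dimension not covered by Heil and Pardon, the predicted number $2n=10$ is always attained. In one respect we fall short of the conjecture as stated: without the condition on the centers of curvature, we do not prove that the point on ten normals can be taken inside $K$.

\subsection*{The structure theorem for medial sheets}
Our plan resembles that of Damon's study of the global medial structure of regions in $\R^3$ \cite{D}. He regards the medial axis as the Maxwell set of a family of distance functions. He cuts it into components over which the homology splits, and uses global topology to constrain the attaching of the sheets. We use none of his theorems and assume no genericity, and we work with the entire family of functions in place of its minima.

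The medial axis is the first of a sequence of Maxwell sets $D_0,D_1,\dots$, which we call \emph{medial sheets}. On $D_k$, a class of degree $k-1$ dies at the same level at which a class of degree $k$ is born. For surfaces in $\R^3$, sets of this kind were introduced by Edelsbrunner, Stephenson and Thoresen \cite{EST}. We cut out of the family the component $M_{k,l}$ carrying the degrees from $k$ to $l-1$. It is compact, and locally the cuts are visible only along $D_k$ and $D_l$. Globally these sheets must cross (Theorem~\ref{T:structure}), and at a crossing we can count normals.

The components are complexes of sheaves, and we handle them with the microlocal theory of Kashiwara and Schapira \cite{KS}. The device that produces a crossing is due to Tamarkin \cite{T}; see also Guillermou and Schapira \cite{GS}. The new steps are to apply it to a band of degrees, and to determine where such a band acquires new singularities.

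\section{Normals, bars and medial sheets}\label{S:bars}

\subsection*{The family of support functions}
Let $S=S^{n-1}$ with $n\ge3$. Let $h\in C^2(S)$ be the support function of $K$, and let $p(u)=h(u)u+\nabla h(u)$ be the boundary point with outer normal $u$. The map $p\colon S\to\partial K$ is a bijection. The principal radii $0<r_1(u)\le\dots\le r_{n-1}(u)$ are the eigenvalues of $\nabla^2h+h\,\mathrm{Id}$, and $p(u)-r_i(u)u$ is the $i$-th center of curvature. For $v\in\R^n$ and $t\in\R$ put
\[
f_v(u)=h(u)-\langle v,u\rangle,\qquad A_{v,t}=\{u\in S: f_v(u)\le t\},\qquad m(v)=\min f_v .
\]
Let $C(v,t)$ be the set of critical points of $f_v$ with value $t$. Differentiating gives
\begin{equation}\label{E:crit}
u\in C(v,t)\iff v=p(u)-tu ,
\end{equation}
and the Hessian of $f_v$ at such a point has eigenvalues $r_i(u)-t$. Hence the normals through $v$ correspond to the critical points of $f_v$.

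We call $v$ \emph{finite} if $f_v$ has finitely many critical points, and \emph{regular} if $f_v$ is a Morse function. Regular points are dense, by Sard's theorem for the $C^1$ map $(u,t)\mapsto p(u)-tu$.

If $v\notin\inte K$, then $f_v$ has a single minimum point: the outer normal at the point of $K$ nearest to $v$. If $v\in\inte K$, the minimum points correspond to the nearest points of $\partial K$. So the set of $v$ with at least two minimum points is the \emph{medial axis} of $K$, and it lies in $\inte K$.

For $n\ge5$ we shall also use the compact set
\[
Z=\{p(u)-tu:\ u\in S,\ r_1(u)\le t\le r_3(u)\}.
\]

\subsection*{Bars}
Cohomology is \v Cech cohomology with coefficients in $\F=\mathbb Z/2$. The reduced cohomology of the empty set is $\F$, in degree $-1$.

Let $v$ be finite. The spaces $\tilde H^j(A_{v,t})$ are finite-dimensional, and the restriction maps between them are isomorphisms while $t$ stays in an interval $[c,c')$ between consecutive critical values. This system therefore splits into interval summands, the \emph{bars} of degree $j$. For small $\eta>0$, consider
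\begin{equation}\label{E:restr}
\tilde H^j(A_{v,t})\longrightarrow\tilde H^j(A_{v,t-\eta}).
\end{equation}
A bar of degree $j$ begins at $t$ exactly when \eqref{E:restr} is not injective, and one ends at $t$ exactly when it is not surjective. There are two unbounded bars: $(-\infty,m(v))$ in degree $-1$, and $[\max f_v,\infty)$ in degree $n-1$. All bars of degrees $0,\dots,n-2$ are bounded.

\begin{Lemma}\label{L:count}
If $v$ is finite and has $b$ bounded bars, then every neighborhood of $v$ contains a point lying on $2b+2$ normals.
\end{Lemma}

\begin{proof}
We have $|f_v-f_w|\le|v-w|$. By the stability theorem \cite{CEH,CSGO}, the bars of $v$ and $w$ can be matched so that endpoints move by at most $|v-w|$ and unmatched bars have length at most $2|v-w|$. Hence a regular point $w$ close to $v$ has at least $b$ bounded bars. For a Morse function, the critical points correspond bijectively to the finite endpoints of the bars. The two unbounded bars supply one such endpoint each.
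\end{proof}

\subsection*{Medial sheets}

\begin{Definition}
Let $v$ be finite and $k\ge0$. The pair $(v,t)$ is a \emph{$k$-junction} if a bar of degree $k-1$ ends at $t$ and a bar of degree $k$ begins at $t$. The \emph{medial sheet} $D_k$ is the set of $v$ having a $k$-junction $(v,t)$ for which $C(v,t)$ contains at least two points.
\end{Definition}

In particular, $D_0$ consists of the finite points of the medial axis.

\begin{Example}
Let $h(u)=1+\sum_{j=0}^{n-1}a_ju_j^2$, where $a_0<\dots<a_{n-1}$ are small. The critical points of $f_0$ are the coordinate vectors $\pm e_j$, of index $j$. The bounded bars are $[1+a_j,1+a_{j+1})$, in degree $j$, for $0\le j\le n-2$. So all the medial sheets pass through the origin.
\end{Example}

\section{Decomposition of the family into components}\label{S:cut}

\subsection*{Facts about microsupports}
We work in the bounded derived category of sheaves of $\F$-vector spaces. The microsupport $\MS(G)$ of a complex $G$ on a manifold $X$ is a closed conic subset of $T^*X$ lying over $\supp G$. The following facts are proved in \cite{KS}, whose numbering we give.
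\begin{enumerate}
\item[(S1)] (5.1.3, 5.3.2, 5.4.5) In a distinguished triangle, the microsupport of each term lies in the union of the other two. The set $\MS(G)$ lies in the zero section over an open set if and only if the cohomology sheaves of $G$ are locally constant there. For a nonzero complex supported at one point, it is the whole cotangent fiber.
\item[(S2)] (5.3.3) If $g$ is $C^1$ and $dg\ne0$ on $\{g=0\}$, the nonzero covectors in $\MS(\F_{\{g\ge0\}})$ are the positive multiples of $dg$ at points of $\{g=0\}$.
\item[(S3)] (5.4.4, 5.4.5) Let $q$ be a submersion. The microsupports of $q^{-1}G$ and $q^!G$ are the pullback of $\MS(G)$. If $q$ is proper on $\supp G'$ and $\zeta\in\MS(Rq_*G')$, then $q^*\zeta\in\MS(G')$ at some point of the fiber.
\item[(S4)] (5.4.14) If $\MS(G)\cap\MS(G')$ lies in the zero section, then $\MS(\sHom(G,G'))$ lies in the fiberwise difference $\MS(G')-\MS(G)$.
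\item[(S5)] (5.4.19) If $G$ has compact support, and $\varphi$ is a smooth function whose differential never lies in $\MS(G)$, then $R\Gamma(X;G)=0$.
\end{enumerate}

Let $E=\R^n\times\R$, with points $e=(v,t)$ and covectors $(\xi,\tau)$. For a complex $G$ on $E$ put
\[
\Sigma_e(G)=\{x\in\R^n:(e;x,1)\in\MS(G)\}.
\]
Let $B\subset\R^n$ be a convex body. We say that $G$ is \emph{$B$-directed} if every covector in $\MS(G)$ has the form $(\tau x,\tau)$ with $\tau\ge0$ and $x\in B$. When $B$ is the unit ball we say \emph{directed}.

Let $\gamma\subset E$ be the cone on which all these covectors are nonpositive. Let $E_\gamma$ be $E$ with the topology whose open sets are the usual open sets $O$ with $O+\gamma=O$.
\begin{enumerate}
\item[(S6)] (Section 3.5 and 5.2.3; see also \cite[Section 1]{KS2}) Pullback by the identity map $E\to E_\gamma$ is an equivalence from the bounded derived category of $E_\gamma$ onto the category of $B$-directed complexes.
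\end{enumerate}
Pullback is exact and preserves stalks. This has two consequences.

\begin{Lemma}\label{L:directed}
Let $G$ be $B$-directed.
\begin{enumerate}
\item Its truncations and its cohomology sheaves are $B$-directed.
\item Suppose $G$ is a sheaf and $V\subset G_e$ is finite-dimensional. Then the subsheaf generated near $e$ by $V$ is $B$-directed near $e$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $G$ as the pullback of $G'$. Part (1) follows from exactness. For (2), a basis of $V\subset G'_e$ extends to sections of $G'$ over one open neighborhood of $e$ in $E_\gamma$. These sections generate a subsheaf of $G'$. Its pullback is $B$-directed and agrees near $e$ with the subsheaf in question.
\end{proof}

\subsection*{Cutting by degree}
Let $\pi\colon S\times E\to E$ be the projection, and let
\[
U=\{(u,v,t):f_v(u)\le t\}.
\]
Let $\cF$ be the cone of the natural map $\F_E\to R\pi_*\F_U$. By proper base change, $H^j(\cF)_{(v,t)}=\tilde H^j(A_{v,t})$.

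The differential of $t-f_v(u)$ has $S$-component $-df_v$ and $E$-component $(u,1)$. By (S2) and (S3), $\cF$ is directed and
\begin{equation}\label{E:SSF}
\Sigma_e(\cF)\subset C(e).
\end{equation}

For $k\ge0$ let $X_k=\tau_{<k}\cF$ be the truncation to degrees less than $k$. For $0\le k<l\le n-2$ we define the \emph{component}
\[
M_{k,l}=\tau_{\ge k}\tau_{<l}\cF .
\]
These complexes are directed, by Lemma~\ref{L:directed}. The triangle $X_k\to X_l\to M_{k,l}$ gives
\begin{equation}\label{E:SSM}
\Sigma_e(M_{k,l})\subset\Sigma_e(X_k)\cup\Sigma_e(X_l).
\end{equation}

\begin{Lemma}\label{L:support}
Each $M_{k,l}$ has compact support. If $n\ge5$, then $\supp M_{1,3}\subset Z\times\R$.
\end{Lemma}

\begin{proof}
For large $|v|$, the function $f_v/|v|$ is $C^2$-close to a linear height function. It then has just two critical points, both nondegenerate, so $A_{v,t}$ is empty, contractible or all of $S$. For bounded $v$ and large $|t|$, it is empty or all of $S$. In all these cases there is no reduced cohomology in degrees $0,\dots,n-2$.

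Now suppose $H^j(A_{v,t})\neq0$ with $j\in\{1,2\}$. By continuity of \v Cech cohomology, a nonzero class extends to $A_{v,t+2\varepsilon}$ for all small $\varepsilon>0$. Choose a regular $w$ with $|w-v|<\varepsilon$. Since
\[
A_{v,t}\subset A_{w,t+\varepsilon}\subset A_{v,t+2\varepsilon},
\]
we have $H^j(A_{w,t+\varepsilon})\ne0$. So $f_w$ has a critical point $u$ of index $j$. By \eqref{E:crit}, $w=p(u)-su$ with $r_j(u)<s<r_{j+1}(u)$, and hence $w\in Z$. As $Z$ is closed, the claim follows.
\end{proof}

The covectors of $\cF$ come from points of the unit sphere. A cut can create covectors coming from the open unit ball, and the next result says where.

\begin{Proposition}[Local structure of a cut]\label{P:local}
Let $k\ge0$ and $e=(v,t)$.
\begin{enumerate}
\item $\Sigma_e(X_k)\subset\conv C(e)$.
\item If $v$ is finite and $e$ is not a $k$-junction, then $\Sigma_e(X_k)\subset C(e)$.
\end{enumerate}
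\end{Proposition}

The proof is given in Section~\ref{S:local}. Part (1) is an instance of a general convexity property of truncation \cite[Exercise V.6]{KS}; we prove it together with (2).

\section{General structure theorem}\label{S:structure}

\begin{Thm}[Structure theorem for medial sheets]\label{T:structure}
Let $K\subset\R^n$ be a smooth convex body, $n\ge3$, all of whose interior points are finite.
\begin{enumerate}
\item For each $l$ with $1\le l\le n-2$, the medial axis meets the sheet $D_l$.
\item Suppose also that $n\ge5$ and that all points of $Z$ are finite. Then there are $v\in Z$ and $t_1\ne t_2$ such that each of $(v,t_1)$ and $(v,t_2)$ is a $1$-junction or a $3$-junction.
\end{enumerate}
\end{Thm}

In (2), the proof shows that $D_1$ meets $D_3$, or else one of these sheets meets itself at two different levels. Both parts are proved in Section~\ref{S:global}.

\section{Concurrent normals}\label{S:normals}

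\begin{Thm}\label{T:eight}
If $n\ge4$, every smooth convex body in $\R^n$ has an interior point lying on eight normals.
\end{Thm}

\begin{proof}
An interior point that is not finite lies on infinitely many normals, so we may assume that all interior points are finite. By Theorem~\ref{T:structure}(1), some point $v$ of the medial axis lies on $D_2$. The junction supplies bars of degrees $1$ and $2$. The set $A_{v,m(v)}$ is finite and has at least two points, so there is also a bar of degree $0$. These three bars are bounded because $2\le n-2$. Apply Lemma~\ref{L:count} in $\inte K$.
\end{proof}

\begin{Thm}\label{T:ten}
Let $K\subset\R^n$ be a smooth convex body with $n\ge5$. Every open set $\Omega$ containing $Z\cup\inte K$ contains a point lying on ten normals. In particular:
\begin{enumerate}
\item some point of $\R^n$ lies on ten normals;
\item if $p(u)-r_3(u)u\in\inte K$ for all $u$, then some interior point lies on ten normals.
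\end{enumerate}
\end{Thm}

\begin{proof}
We may assume that all points of $\Omega$ are finite. Take $v,t_1,t_2$ from Theorem~\ref{T:structure}(2).

If one junction has type $1$ and the other has type $3$, then $v$ has bars of degrees $0,1,2,3$. If both have the same type $k$, then $v$ has two bars of degree $k-1$ with different right endpoints, and two bars of degree $k$ with different left endpoints. In either case there are four distinct bars. They are bounded, since their degrees lie between $0$ and $3\le n-2$. Lemma~\ref{L:count} gives a point of $\Omega$ on ten normals.

For (1) take $\Omega=\R^n$. Under the hypothesis of (2), convexity and $r_1>0$ give $Z\subset\inte K$, and we take $\Omega=\inte K$.
\end{proof}

Comparing with the ellipsoid, we obtain the following.

\begin{Corollary}\label{C:five}
Among smooth convex bodies in $\R^5$, the least possible value of the maximal number of normals through a point of $\R^5$ is exactly ten. The concurrent normals conjecture holds for every smooth convex body in $\R^5$ whose third centers of curvature are interior points.
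\end{Corollary}

\begin{Example}
For any smooth $K$, the outer parallel bodies have the same centers of curvature as $K$. So all sufficiently large ones satisfy the hypothesis of Theorem~\ref{T:ten}(2). The hypothesis also holds whenever $\max r_3<2\min r_1$. Indeed, by Blaschke's rolling theorem, $K$ contains the ball of radius $\min r_1$ tangent to $\partial K$ at any given point.
\end{Example}

\section{Local structure of a cut}\label{S:local}

\begin{proof}[Proof of Proposition~\ref{P:local}]
Write $f=f_v$ and $C=C(e)$. If $C$ is empty, then by \eqref{E:SSF} and (S1) the cohomology sheaves of $\cF$ are locally constant near $e$, and there is nothing to prove.

Otherwise write $C=C_1\sqcup\dots\sqcup C_s$. For (1) we take $s=1$. For (2) we take the $C_i$ to be the individual points of $C$. Choose disjoint closed neighborhoods $N_i\subset S$ of the $C_i$, and put $B_i=\conv N_i$. It suffices to show that
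\begin{equation}\label{E:goal}
\Sigma_e(X_k)\subset B_1\cup\dots\cup B_s ,
\end{equation}
since we can then shrink the $N_i$. Let $\chi\colon S\to[0,1]$ be smooth, supported in $\bigcup N_i$, and equal to $1$ near $C$.

\medskip\noindent\emph{Step 1: raising the critical points.}
We choose a $C^2$ function $\rho\ge0$, supported in $\bigcup N_i$, for which $t$ is a regular value of $f+\rho$. We use the following consequence of compactness. If a function is sufficiently $C^1$-close to $f$, then its critical points at level $t$ lie in the neighborhood of $C$ where $\chi=1$.

For (1), take $g\in C^\infty(S)$ which is $C^1$-close to $f$. By Sard's theorem there is a small $\eta\ge\max|g-f|$ such that $t-\eta$ is a regular value of $g$. Then $\rho=\chi\cdot(g-f+\eta)$ has the required properties, because $f+\rho=g+\eta$ where $\chi=1$.

For (2), take $\rho=\eta\chi$, where $\eta>0$ is small and $f$ has no critical value in $[t-\eta,t)$. For $0\le\theta\le1$, the function $f+\eta(\chi+\theta(1-\chi))$ equals $f+\eta$ near $C$, so it has $t$ as a regular value. Its sublevel sets at $t$ therefore form a nested isotopy as $\theta$ varies. Consequently
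\begin{equation}\label{E:he}
A_{v,t-\eta}\subset A^+:=\{f+\rho\le t\}\quad\text{is a homotopy equivalence.}
\end{equation}

\medskip\noindent\emph{Step 2: separating the local contributions.}
Define $U^+\subset U$ and $\cF^+$ as we defined $U$ and $\cF$, with $h+\rho$ in place of $h$. Near $e$, the microsupport of $\cF^+$ lies in the zero section. So its cohomology sheaves are constant near $e$, with finite-dimensional stalks $\tilde H^j(A^+)$.

The kernel of $\F_U\to\F_{U^+}$ is supported in the disjoint closed sets $N_i\times E$. It is therefore a direct sum of sheaves $L_i$ with $\supp L_i\subset N_i\times E$. Put $P_i=R\pi_*L_i$ and $P=\bigoplus P_i$. The octahedral axiom gives a distinguished triangle
\begin{equation}\label{E:tri}
P\longrightarrow\cF\longrightarrow\cF^+\longrightarrow P[1].
\end{equation}
By (S1) and (S2), every covector of $\MS(L_i)$ has $E$-component $(\tau u,\tau)$ with $\tau\ge0$ and $u\in N_i$. By (S3), $P_i$ is $B_i$-directed on all of $E$. By Lemma~\ref{L:directed}, so are $\tau_{<k}P_i$ and $H^k(P_i)$.

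\medskip\noindent\emph{Step 3: truncating.}
Near $e$, the sheaf $H^{k-1}(\cF^+)$ is constant with stalk $V=\tilde H^{k-1}(A^+)$. Let
\[
\delta\colon H^{k-1}(\cF^+)\longrightarrow\bigoplus_iH^k(P_i)
\]
be the connecting map of \eqref{E:tri}. Let $Q$ be the cone of $\tau_{<k}P\to X_k$. The maps $\tau_{<k}P\to P$ and $X_k\to\cF$ extend to a morphism from its triangle to \eqref{E:tri}. Comparing the long exact sequences gives
\[
H^j(Q)\simeq
\begin{cases}
H^j(\cF^+),& j\le k-2,\\
\ker\delta,& j=k-1,\\
0,& j\ge k.
\end{cases}
\]
Near $e$ the sheaves in the first line are constant, and $\ker\delta$ is the kernel of a surjection from a constant sheaf onto $\operatorname{im}\delta$. Hence (S1) gives
\[
\Sigma_e(X_k)\subset\bigcup_i\Sigma_e(\tau_{<k}P_i)\ \cup\ \Sigma_e(\operatorname{im}\delta).
\]
The first union lies in $\bigcup B_i$. It remains to treat $\operatorname{im}\delta$.

\medskip\noindent\emph{Step 4: splitting the attaching map.}
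We claim that
\begin{equation}\label{E:split}
\delta_e(V)=\bigoplus_iV_i\qquad\text{for subspaces }V_i\subset H^k(P_i)_e .
\end{equation}
For (1) this is trivial, since $s=1$. For (2), the stalk of \eqref{E:tri} at $e$ and \eqref{E:he} give an exact sequence
\begin{multline*}
\tilde H^{k-1}(A_{v,t})\to\tilde H^{k-1}(A_{v,t-\eta})\xrightarrow{\ \delta_e\ }\bigoplus_iH^k(P_i)_e\\
\to\tilde H^k(A_{v,t})\to\tilde H^k(A_{v,t-\eta}).
\end{multline*}
If no bar of degree $k-1$ ends at $t$, then $\delta_e=0$. If no bar of degree $k$ begins at $t$, then $\delta_e$ is surjective. Since $e$ is not a $k$-junction, one of these holds, and each implies \eqref{E:split}.

The subsheaf $\operatorname{im}\delta$ is generated near $e$ by the finite-dimensional space of germs $\delta_e(V)$. Any two finite spanning sets of this space generate the same subsheaf on a small enough neighborhood of $e$. By \eqref{E:split}, $\operatorname{im}\delta$ is therefore, near $e$, the direct sum of the subsheaves of $H^k(P_i)$ generated by the $V_i$. The $i$-th summand is $B_i$-directed near $e$, by Lemma~\ref{L:directed}(2). This proves \eqref{E:goal}.
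\end{proof}

\section{Global crossing of the medial sheets}\label{S:global}

\subsection*{Sliding one complex past another}
Let $G$ and $M$ be directed complexes on $E$, and let $M$ have compact support. We call $c\in\R$ a \emph{crossing number} of $(G,M)$ if there are $v$, $t$ and $x$ with
\begin{equation}\label{E:cross}
x\in\Sigma_{(v,t)}(G)\cap\Sigma_{(v,t+c)}(M).
\end{equation}
Let $M_c$ be the pullback of $M$ by $(v,t)\mapsto(v,t+c)$. On $E\times\R$ define
\[
q_1(v,t,c)=(v,t),\qquad q_2(v,t,c)=(v,t+c),\qquad q(v,t,c)=c .
\]
Following Tamarkin \cite{T}, we form the complex
\[
\cH=Rq_*\,\sHom(q_1^{-1}G,\ q_2^!M)
\]
on $\R$. The next lemma is the standard estimate for it, in the form we need.

\begin{Lemma}\label{L:slide}
Every covector $(c;\sigma)$ in $\MS(\cH)$ has $\sigma\ge0$, and $\sigma>0$ only if $c$ is a crossing number. If $i_c$ is the inclusion of the point $c$, then $i_c^!\cH\simeq\RHom(G,M_c)$.

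In particular, on an open interval without crossing numbers, $\cH$ is locally constant and $\RHom(G,M_c)$ is independent of $c$.
\end{Lemma}

\begin{proof}
By (S3), the covectors of $q_1^{-1}G$ have the form $(\tau x,\tau,0)$, and those of $q_2^!M$ have the form $(\tau'x',\tau',\tau')$, with $\tau,\tau'\ge0$. Two such covectors agree only when both vanish, so (S4) applies. The map $q$ is proper on $q_2^{-1}(\supp M)$. Hence $(c;\sigma)\in\MS(\cH)$ implies that
\[
(\tau'x'-\tau x,\ \tau'-\tau,\ \tau')=(0,0,\sigma)
\]
for some such pair at a point $(v,t,c)$. Thus $\sigma=\tau=\tau'\ge0$. If $\sigma>0$, then $x=x'$, which is \eqref{E:cross}.

Let $j\colon E\times\{c\}\to E\times\R$ be the inclusion. By \cite[3.1.9 and 3.1.13]{KS},
\[
i_c^!\cH\simeq\RHom(j^{-1}q_1^{-1}G,\ j^!q_2^!M)\simeq\RHom(G,M_c).
\]
The last assertion follows from (S1).
\end{proof}

The next observation uses the fact that the functions $f_v$ live on a strictly convex hypersurface.

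\begin{Lemma}\label{L:inside}
Suppose that each of $G$ and $M$ is one of the complexes $X_k$ or $M_{k,l}$. If \eqref{E:cross} holds with $c\ne0$, then $|x|<1$, and each of $C(v,t)$ and $C(v,t+c)$ has at least two points.
\end{Lemma}

\begin{proof}
By \eqref{E:SSM} and Proposition~\ref{P:local}(1), $x$ lies in the convex hull of each of these two subsets of $S$. If $|x|=1$, then $x$ is an extreme point of the unit ball, so it belongs to both subsets. This gives $t=f_v(x)=t+c$, a contradiction. Hence $|x|<1$, and neither subset can be a single point.
\end{proof}

\subsection*{Crossing the medial axis}

\begin{proof}[Proof of Theorem~\ref{T:structure}(1)]
Put $M=M_{0,l}$, and for $c\in\R$ let
\[
W_c=\{(v,t):t<m(v)+c\}.
\]
Let $\Gamma=\partial W_0$ be the graph of $m$. The set $A_{v,t}$ is empty exactly on $W_0$. Hence $X_0=\F_{W_0}[1]$, the complex $M$ vanishes on $W_0$, and
\[
\RHom(X_0,M_c)\simeq R\Gamma(W_c;M)[-1].
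\]

We first show that $H^{n-1}(\Gamma;M)\ne0$. Every set $A_{v,m(v)}$ is finite and nonempty: for interior $v$ this is our hypothesis, and for other $v$ it is a single point. So $\cF|_\Gamma$ is concentrated in degree $0$, and $M|_\Gamma\simeq\cF|_\Gamma$. Let $Y=U\cap\pi^{-1}(\Gamma)$. Since $\Gamma$ is contractible, proper base change gives
\[
H^{n-1}(\Gamma;M)\simeq H^{n-1}(Y).
\]
The projection $Y\to S$ has the continuous section $u\mapsto(u,p(u),0)$. So $H^{n-1}(S)=\F$ injects into this group.

Suppose that $(X_0,M)$ has no positive crossing number. For large $c$ the set $W_c$ contains $\supp M$, so $R\Gamma(W_c;M)=R\Gamma(E;M)$. This vanishes by (S5) with $\varphi=-t$. By Lemma~\ref{L:slide}, $R\Gamma(W_c;M)=0$ for every $c>0$. As $c$ decreases to $0$, the sets $W_c\cap\supp M$ form a fundamental system of neighborhoods of $\overline{W_0}\cap\supp M$ in the compact set $\supp M$. Therefore
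\[
H^{n-1}(\Gamma;M)=H^{n-1}(\overline{W_0};M)=\varinjlim_{c\to0^+}H^{n-1}(W_c;M)=0,
\]
which is a contradiction.

So \eqref{E:cross} holds for $(X_0,M)$ with some $c>0$. The complex $X_0$ is locally constant off $\Gamma$, so $t=m(v)$. By Lemma~\ref{L:inside}, $|x|<1$ and $f_v$ has at least two minimum points. Thus $v$ lies on the medial axis. In particular it is interior, and hence finite.

The point $e=(v,t+c)$ is not on $\Gamma$, so $\Sigma_e(X_0)$ is empty and \eqref{E:SSM} gives $x\in\Sigma_e(X_l)$. Since $x\notin S$, Proposition~\ref{P:local}(2) shows that $e$ is an $l$-junction. By Lemma~\ref{L:inside}, $C(e)$ has at least two points, so $v\in D_l$.
\end{proof}

\subsection*{Crossing a component with itself}

\begin{proof}[Proof of Theorem~\ref{T:structure}(2)]
Put $M=M_{1,3}$. By part (1) there is a $2$-junction, and hence a bar of degree $2$. So $M\ne0$.

Form $\cH$ for the pair $(M,M)$, and suppose there is no nonzero crossing number. By Lemma~\ref{L:slide}, $\cH$ is locally constant on $\R\setminus\{0\}$. It vanishes for large $|c|$, because $\supp M$ is compact. So $\cH$ is supported at $0$. It is not zero, since
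\[
H^0(i_0^!\cH)=\operatorname{Hom}(M,M)
\]
contains the identity of $M$. By (S1), $\MS(\cH)$ is then the whole cotangent fiber at $0$. This contradicts the inequality $\sigma\ge0$ of Lemma~\ref{L:slide}.

Hence there are $v$, $x$ and $t_1\neq t_2$ with
\[
x\in\Sigma_{(v,t_1)}(M)\cap\Sigma_{(v,t_2)}(M).
\]
By Lemma~\ref{L:support}, $v\in Z$, so $v$ is finite. By Lemma~\ref{L:inside}, $|x|<1$. By \eqref{E:SSM} and Proposition~\ref{P:local}(2), each $(v,t_i)$ is a $1$-junction or a $3$-junction.
\end{proof}

\section{Discussion and open questions}

We end with three limitations of these results.
\begin{enumerate}
\item The point in Theorem~\ref{T:eight} is interior because one of the two crossing sheets is the medial axis. The sheets $D_1$ and $D_3$ can leave $K$. Can all their crossings lie outside $K$, and can this happen for a smooth body in $\R^5$ with no interior point on ten normals? By Theorem~\ref{T:ten}, such a body must have a third center of curvature outside its interior, although some point of $\R^5$ lies on ten of its normals.
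\item We have assumed a $C^2$ boundary of positive curvature. For $n=4$, Theorem~\ref{T:eight} is thus a new proof of a special case of Pardon's theorem, and its new content is for $n\ge5$. Approximation does not remove the assumption, since normals can merge in a limit. Does the structure theorem hold for arbitrary convex bodies?
\item A crossing involves two junctions, and each junction supplies two bars. The method therefore stops at ten normals, and we make no claim about the number $2n$ for $n\ge6$. Does every smooth convex body in $\R^6$ have a point on twelve normals?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{CSGO} F Chazal, V de Silva, M Glisse, S Oudot, \emph{The structure and stability of persistence modules}, Springer (2016).

\bibitem{CEH} D Cohen-Steiner, H Edelsbrunner, J Harer, \emph{Stability of persistence diagrams}, Discrete Comput. Geom. 37 (2007) 103--120.

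\bibitem{CFG} H\,T Croft, K\,J Falconer, R\,K Guy, \emph{Unsolved problems in geometry}, Springer (1991).

\bibitem{D} J Damon, \emph{The global medial structure of regions in $\R^3$}, Geom. Topol. 10 (2006) 2385--2429.

\bibitem{EST} H Edelsbrunner, E Stephenson, M\,H Thoresen, \emph{The mid-sphere cousin of the medial axis transform}, preprint (2025).

\bibitem{GP} A Grebennikov, G Panina, \emph{A note on the concurrent normal conjecture}, Acta Math. Hungar. 167 (2022) 529--532.

\bibitem{GS} S Guillermou, P Schapira, \emph{Microlocal theory of sheaves and Tamarkin's non displaceability theorem}, from ``Homological mirror symmetry and tropical geometry'', Springer (2014) 43--85.

\bibitem{H1} E Heil, \emph{Existenz eines 6-Normalenpunktes in einem konvexen K\"orper}, Arch. Math. (Basel) 32 (1979) 412--416; correction, 33 (1979/80) 496.

\bibitem{H2} E Heil, \emph{Concurrent normals and critical points under weak smoothness assumptions}, Ann. New York Acad. Sci. 440 (1985) 170--178.

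\bibitem{KS} M Kashiwara, P Schapira, \emph{Sheaves on manifolds}, Grundlehren der mathematischen Wissenschaften 292, Springer (1990).

\bibitem{KS2} M Kashiwara, P Schapira, \emph{Persistent homology and microlocal sheaf theory}, J. Appl. Comput. Topol. 2 (2018) 83--113.

\bibitem{MM} Y Martinez-Maure, \emph{On the concurrent normals conjecture for convex bodies}, Mathematika 68 (2022) 620--650.

\bibitem{NP} I Nasonov, G Panina, \emph{On $2n+4$ normals conjecture for convex polytopes in $\R^n$}, arXiv:2510.22695.

\bibitem{NPS} I Nasonov, G Panina, D Siersma, \emph{Concurrent normals problem for convex polytopes and Euclidean distance degree}, Acta Math. Hungar. 174 (2024) 522--538.

\bibitem{P} J Pardon, \emph{Concurrent normals to convex bodies and spaces of Morse functions}, Math. Ann. 352 (2012) 55--71.

\bibitem{S} D Siersma, \emph{Critical point theory for the distance function on PL-spaces}, arXiv:2610.13297.

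\bibitem{T} D Tamarkin, \emph{Microlocal condition for non-displaceability}, from ``Algebraic and analytic microlocal analysis'', Springer Proc. Math. Stat. 269 (2018) 99--223.

\end{thebibliography}

\end{document}
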